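\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\bf Uniform Two-Sided Estimates for Oscillatory Integral Operators with Polynomial Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every real polynomial phase and all $1\le p\le q\le\infty$, we determine the $L^p\to L^q$ norm of the associated one-dimensional oscillatory integral operator, up to constants depending only on the degree and the exponents. The norm is given by testing on rectangles on which the phase does not oscillate. The same holds for multilinear forms in any number of variables, with damping factors and semialgebraic cut-offs, and uniformly in compact families of analytic phases. In particular, the oscillatory and sublevel set estimates of Phong, Stein and Sturm hold without logarithmic factors in every dimension.
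\end{abstract}

\section{Introduction}

An estimate for an oscillatory integral is uniform, or stable, when one constant serves a whole class of phases. We study such estimates for the operators
\begin{equation}\label{op}
T_\lambda f(x)=\int_{\bR}e^{i\lambda S(x,y)}\varphi(x,y)f(y)\,dy
\end{equation}
and their multilinear analogues. The model question is an operator form of van der Corput's lemma. Suppose that $k,l\ge1$ and $|\partial_x^k\partial_y^lS|\ge\mu>0$ on the support of $\varphi$. One asks for the inequality
\begin{equation}\label{model}
\|T_\lambda f\|_{p}\le C|\lambda\mu|^{-\frac1{k+l}}\|f\|_p,\qquad p=\frac{k+l}{k},
\end{equation}
with as little dependence of $C$ on $S$ as possible.

For a fixed phase much is known. The nondegenerate case is due to H\"ormander \cite{H73}. Phong and Stein \cite{PS94,PS97,PS98} obtained the sharp $L^2$ decay and damping estimates for analytic phases, and Rychkov \cite{R} and Greenblatt \cite{G} extended the $L^2$ decay to smooth phases. After work of Shi and Yan \cite{SY} on homogeneous polynomials, Xiao \cite{X} proved \eqref{model} for each analytic phase, with a constant depending on the phase; see also \cite{SXY}. He singled out uniformity as the main remaining problem. Kang and Kim \cite{KK} recently found the sharp $L^2$ bounds without cut-off for quasi-homogeneous polynomials, again with constants depending on the phase.

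On the uniform side, the basic references are Carbery--Christ--Wright \cite{CCW}, Carbery--Wright \cite{CW} and Phong--Stein--Sturm \cite{PSS}. For polynomial phases, \cite{PSS} proves an $n$-linear version of \eqref{model} with an extra factor $\log^{n-1/2}(2+|\lambda|)$, and a sublevel set estimate with logarithmic losses. The logarithm is removed there for bilinear $L^2$ estimates. Shi \cite{Shi} removed it from \eqref{model} for weighted homogeneous polynomials. We shall remove it for all polynomials and all $n$, by computing the norm itself.

Let $n\ge2$ and $\theta\in[0,1]^n$. Put $|\theta|=\sum\theta_j$ and $1/p_j=1-\theta_j$. For a locally integrable function $G$ on $\bR^n$, let $\|G\|_\theta$ be the best constant in
\[
\Big|\int_{\bR^n}G(x)\prod_{j=1}^nf_j(x_j)\,dx\Big|\le \|G\|_\theta\prod_{j=1}^n\|f_j\|_{p_j}
\]
for bounded, compactly supported $f_j$. If $n=2$ and $\theta=(1/q,1/p')$, this is the $L^p\to L^q$ norm of the operator with kernel $G(x,y)$.

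A \emph{box} is a product $R=I_1\times\dots\times I_n$ of bounded intervals of positive length. We call it \emph{flat} for $S$ if
\[
|I_a|\,|I_b|\,\sup_R|\partial_a\partial_bS|\le1\qquad\text{for all }a\ne b.
\]
A set has \emph{complexity at most $d$} if it is a Boolean combination of at most $d$ sets $\{F>0\}$, where the $F$ are real polynomials of degree at most $d$. Our main result is the following.

\begin{theorem}\label{main}
Let $S$ and $P\not\equiv0$ be real polynomials on $\bR^n$ of degree at most $d$, and let $D\subset\bR^n$ have complexity at most $d$. Let $|\theta|\le1$ and $\sigma\ge0$, and put
\begin{equation}\label{B}
B=\sup\Big\{\big(\inf_R|P|\big)^\sigma\prod_{j=1}^n|I_j|^{\theta_j}:\ R\subset D\text{ is flat for }S\Big\}\in[0,\infty],
\end{equation}
with $\sup\emptyset=0$. There is a constant $C=C(n,d,\theta,\sigma)$ such that
\begin{equation}\label{two}
\big\|e^{iS}|P|^\sigma\chi_D\big\|_\theta\ge C^{-1}B,\qquad
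\big\|e^{iS}|P|^z\chi_D\big\|_\theta\le C(1+|z|)^CB\quad(\re z=\sigma).
\end{equation}
\end{theorem}

For example, for every polynomial $S$ on $\bR^2$ and all $1\le p\le q\le\infty$, the operator with kernel $e^{iS}$ has $L^p\to L^q$ norm comparable to
\[
\sup\Big\{|I|^{1/q}|J|^{1/p'}:\ |I|\,|J|\,\sup_{I\times J}|S''_{xy}|\le1\Big\}.
\]
The theorem is false for every $\theta$ with $|\theta|>1$; see Section 6.

Call a multi-index \emph{mixed} if at least two of its entries are nonzero. Theorem \ref{main} has the following consequences.

\begin{theorem}\label{vdc}
Let $S,D$ be as in Theorem \ref{main}, let $\alpha\ne0$ be a multi-index, and put $\theta=\alpha/|\alpha|$. The following hold for all $\lambda\neq0$ and $\mu,\varepsilon>0$, with $C=C(n,d,\alpha)$.

{\rm(i)} If $\alpha$ is mixed and $|\partial^\alpha S|\ge\mu$ on $D$, then
\[
\|e^{i\lambda S}\chi_D\|_\theta\le C|\lambda\mu|^{-1/|\alpha|}.
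\]

{\rm(ii)} If $\alpha$ is mixed and $\re z=1/|\alpha|$, then
\[
\big\|e^{i\lambda S}|\partial^\alpha S|^z\chi_D\big\|_\theta\le C(1+|z|)^C|\lambda|^{-1/|\alpha|}.
\]

{\rm(iii)} If $|\partial^\alpha S|\ge\mu$ on $D$, then
\[
\|\chi_{D\cap\{|S|\le\varepsilon\}}\|_\theta\le C(\varepsilon/\mu)^{1/|\alpha|}.
\]

Suppose instead that $D\subset[0,1]^n$ and $|\partial^\beta S|\ge\mu$ on $D$ for all $\beta$ in a set $\mathcal V$ of mixed (respectively, nonzero) multi-indices. Then the estimate in {\rm(i)} (respectively, {\rm(iii)}) holds for every real vector $\alpha$ in the convex hull of $\mathcal V+[0,\infty)^n$.
\end{theorem}

Parts (i) and (iii) are the estimates of \cite{PSS} without logarithms. For $\alpha=(1,1)$, part (ii) is a uniform version of the damping estimate of \cite{PS98}. Such a version was proved in \cite{Shi} for weighted homogeneous phases, with a different class of cut-offs.

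\begin{coro}\label{cor}
The estimate \eqref{model} holds for every real polynomial $S$, with $C=C(\deg S)\|\widehat\varphi\|_{1}$.
\end{coro}

If $S=\sum a_{k,l}x^ky^l$ is weighted homogeneous and $a_{k,l}\ne0$, then $\partial_x^k\partial_y^lS=k!\,l!\,a_{k,l}$. So Corollary \ref{cor} contains the main theorem of \cite{Shi}. Our argument also applies to analytic phases.

\begin{theorem}\label{analytic}
Theorems \ref{main} and \ref{vdc} remain true for $D\subset[0,1]^n$ if $S$, $P$ and the functions defining $D$ are of the form $F(\cdot,t)$, $t\in\mathcal T$. Here $\mathcal T\subset\bR^m$ is compact and each $F$ is real analytic near $[0,1]^n\times\mathcal T$. The constants then depend on these families, but not on $t,\lambda,\mu,\varepsilon$.
\end{theorem}

Thus Xiao's estimate is stable under analytic deformations and extends to $n$ variables. We do not prove \eqref{model} for arbitrary $C^\infty$ phases. Section 6 treats smooth phases of two-sided finite type and describes an obstacle in the general case.

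The proof uses neither resolution of singularities nor Hardy spaces. We cover the domain by boxes whose sides are determined by all derivatives of the functions involved. The key fact is that the boxes meeting a coordinate line form boundedly many chains, along which all sides and all these functions essentially increase together.

Several ingredients are borrowed. Decomposition into rectangles with almost orthogonality goes back to \cite{PS94,PS97}, and stopping-time rectangles appear in \cite{G}. Our side lengths behave like the slowly varying temperate metrics of \cite{H79}. Lemma \ref{colour} adapts Thom's lemma on signs of derivatives. Section 4 uses the weak-type device from the Hardy--Littlewood--Paley inequality, which also appears in \cite{SY,X,Shi}. Single-box estimates are combined through linear programming, in the spirit of \cite{PSS,GGX}.

The letters $C$ and $c$ denote positive constants that may change from line to line, and $A\approx A'$ means $cA\le A'\le CA$. Inequalities between multi-indices, and their minimum $\wedge$, are taken componentwise. The unit multi-indices are $e_1,\dots,e_n$.

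\section{Preliminaries}

We work with a class of functions that contains both polynomials and analytic functions. Let $Q=[0,1]^n$. For real $F\in C^\infty(Q)$ put
\[
m_\gamma(x)=m^F_\gamma(x)=\max_{\beta\le\gamma}|\partial^\beta F(x)|.
\]

\begin{defn}
Let $N\ge1$, $\bN=(N,\dots,N)$, and let $M=(M_\gamma)$ be a family of constants $M_\gamma\ge1$. We write $F\in\cP(N,M)$ if $m_\gamma\le M_\gamma\, m_{\gamma\wedge\bN}$ on $Q$ for every $\gamma$.
\end{defn}

This class is closed under multiplication by real constants. It contains all polynomials of degree at most $N$, whatever $M$ is. All our results will follow from the next theorem.

\begin{theorem}\label{general}
Let $S\in C^\infty(Q)$ be real. Suppose that $\cP(N,M)$ contains $P\not\equiv0$ and all $\partial_a\partial_bS$ with $a\ne b$. Let $D\subset Q$ be a Boolean combination of at most $d$ sets $\{F>0\}$ with $F\in\cP(N,M)$. If $|\theta|\le1$ and $\sigma\ge0$, then \eqref{two} holds with $C=C(n,N,M,d,\theta,\sigma)$.
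\end{theorem}

Until its proof is complete, constants may depend on these parameters and on the orders of the derivatives that occur.

\begin{lemma}\label{taylor}
If $F\in\cP(N,M)$ and $x,x+h\in Q$, then
\[
m_\gamma(x+h)\le C\sum_{\beta\le\bN}m_{\gamma+\beta}(x)|h^\beta|.
\]
\end{lemma}

\begin{proof}
By iteration it suffices to treat $h=te_j$. The function $m_{\gamma+Ne_j}$ is Lipschitz, and its $x_j$-derivative is bounded by $m_{\gamma+(N+1)e_j}\le Cm_{\gamma+Ne_j}$. By Gronwall's inequality it is at most $Cm_{\gamma+Ne_j}(x)$ between $x$ and $x+h$. Now apply Taylor's formula, with remainder of order $N$, to each $\partial^\beta F$ with $\beta\le\gamma$.
\end{proof}

In particular, if $F\not\equiv0$, then at every point some derivative of $F$ is nonzero. The zero set of $F$ therefore lies in countably many hypersurfaces and has measure zero.

Let $M_*$ be the largest $M_\gamma$ with $\gamma\le(2N+1,\dots,2N+1)$. Divide $Q$ into boundedly many congruent cubes of side $\ell\le1/(2M_*)$. It suffices to prove the upper bound on one of these cubes, whose interior we call $U$.

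Let $\cF$ consist of $P$, the mixed derivatives $\partial_a\partial_bS$, the functions defining $D$, and the $2n$ functions $x_j-\mathrm{const}$ that vanish on the faces of $U$. We omit those that vanish identically. The set
\[
\Omega=\{x\in U:\ F(x)\ne0\text{ for all }F\in\cF\}
\]
has full measure in $U$. For $x\in\Omega$ define
\[
r_j(x)=\min_{F\in\cF}\ \min_{\gamma\le\bN}\ \frac{m^F_\gamma(x)}{m^F_{\gamma+e_j}(x)}.
\]
Then $r_j(x)$ is at most the distance from $x$ to either face of $U$ perpendicular to $e_j$. For arbitrary $\gamma$ we have
$m_{\gamma+e_j}\le Cm_{(\gamma\wedge\bN)+e_j}\le Cr_j^{-1}m_\gamma$. Hence
\begin{equation}\label{symbol}
m_{\gamma+\beta}(x)\le Cr(x)^{-\beta}m_\gamma(x),\qquad x\in\Omega,\ F\in\cF.
\end{equation}

\begin{lemma}\label{compare}
Let $x\in\Omega$, $y\in U$, $F\in\cF$, and put $\Gamma=1+\max_j|y_j-x_j|/r_j(x)$.

{\rm(i)} We have $m_\gamma(y)\le C\Gamma^{nN}m_\gamma(x)$.

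{\rm(ii)} If $y\in\Omega$, then $r_j(y)\le C\Gamma^{2nN}r_j(x)$ for all $j$.

{\rm(iii)} There is $c_0\in(0,1)$ such that every $y\in\bR^n$ with $|y_j-x_j|\le c_0r_j(x)$ for all $j$ lies in $\Omega$, satisfies $r_j(y)\approx r_j(x)$ for all $j$, and satisfies
\begin{equation}\label{tenth}
|\partial^\gamma F(y)-\partial^\gamma F(x)|\le\tfrac1{10}m_\gamma(x),\qquad\gamma\le(N+1,\dots,N+1).
\end{equation}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{taylor} and \eqref{symbol}. For (ii), put $h=y-x$ and expand around $y$. Using \eqref{symbol} at $y$, then (i), then \eqref{symbol} at $x$, we get
\begin{align*}
m_{\gamma+e_j}(x)&\le C\sum_{\beta\le\bN}m_{\gamma+\beta+e_j}(y)|h^\beta|
\le\frac{C}{r_j(y)}\sum_{\beta\le\bN}m_{\gamma+\beta}(y)|h^\beta|\\
&\le\frac{C\Gamma^{nN}}{r_j(y)}\sum_{\beta\le\bN}m_{\gamma+\beta}(x)|h^\beta|
\le\frac{C\Gamma^{2nN}}{r_j(y)}\,m_\gamma(x).
\end{align*}
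This proves (ii). In (iii) we have $y\in U$ because $c_0<1$. By the mean value theorem, (i) and \eqref{symbol}, the left side of \eqref{tenth} is at most $Cc_0m_\gamma(x)$. This gives \eqref{tenth} for small $c_0$. It follows that $m_\gamma(y)/m_\gamma(x)\in[0.9,1.1]$ for these $\gamma$, which gives the other assertions.
\end{proof}

\begin{lemma}\label{centres}
Let $L$ be a line parallel to $e_j$ that meets $\Omega$. There is a set $Z\subset L$ of at most $C$ points, containing $(L\cap U)\setminus\Omega$, such that $r_j(x)\ge c\dist(x,Z)$ on $L\cap\Omega$.
\end{lemma}

\begin{proof}
Parametrize the segment $L\cap\overline U$ by $t=x_j$. Fix $F\in\cF$ and $\gamma\le\bN$. For $\beta\le\gamma$ let $g_\beta$ be the restriction of $\partial^\beta F$ to the segment. Let $A>0$ be the maximum of $m_{\gamma+Ne_j}$ on it. Then $|g_\beta^{(k)}|\le M_*A$ for $k\le N+1$. For some $g=g_\beta$ and some $k\le N$, the function $|g^{(k)}|$ takes the value $A$. By the choice of $\ell$, we have $|g^{(k)}|\ge A/2$ on the whole segment.

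Let $Z_0$ consist of the endpoints of the segment and the zeros of $g,\dots,g^{(k-1)}$. By Rolle's theorem it has at most $N^2+2$ points. Put $\delta=\dist(t,Z_0)\le1$. Suppose that $i<k$, $s\le\delta$ and $|g^{(i+1)}|\ge A'$ on $(t-s,t+s)$. Since $g^{(i)}$ has no zero there, $|g^{(i)}|\ge A's/2$ on $(t-s/2,t+s/2)$. Iterating, we find
\begin{equation}\label{floor}
m_\gamma(t)\ge|g(t)|\ge cA\delta^N.
\end{equation}
For $\gamma=0$ this shows that $Z_0$ contains the zeros of $F$.

Consider the Taylor polynomials of degree $N$ of all the $g_\beta$ at all points of $Z_0$. Obtain $Z$ by adding to $Z_0$ the real parts of the complex roots of those that are not identically zero. Let $t\notin Z$, and let $q$ be the Taylor polynomial of $g_\beta$ at a point of $Z_0$ nearest to $t$. By \eqref{floor},
\[
|g_\beta(t)-q(t)|+|g_\beta'(t)-q'(t)|\le CA\delta^N\le Cm_\gamma(t).
\]
Also $|q'(t)|\le N|q(t)|/\dist(t,Z)$. Hence $|g'_\beta(t)|\le Cm_\gamma(t)/\dist(t,Z)$ for all $\beta\le\gamma$, and so $m_{\gamma+e_j}(t)\le Cm_\gamma(t)/\dist(t,Z)$. Finally take the union of the sets $Z$ over $F$ and $\gamma$.
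\end{proof}

Call a product $R=\prod I_j$ of half-open dyadic intervals \emph{adapted} if it contains a point $x_R\in\Omega$ with
\[
|I_j|\le\tfrac12c_0r_j(x_R)<2|I_j|\qquad(1\le j\le n).
\]
Fix one such point for each $R$. We write $\rho_j(R)=|I_j|$ and $F_R=|F(x_R)|$. We also write $I_j^*$ for the concentric triple of $I_j$, and $R^*=\prod I_j^*$. For $a\neq b$ put
\[
h_{ab}(R)=|\partial_a\partial_bS(x_R)|,\qquad\omega_{ab}(R)=h_{ab}(R)\rho_a(R)\rho_b(R).
\]

The adapted boxes cover $\Omega$. By Lemma \ref{compare} and \eqref{symbol}, we have $R^*\subset\Omega$, and on $R^*$
\begin{equation}\label{onbox}
r_j\approx\rho_j(R),\qquad 0.9F_R\le|F|\le1.1F_R,\qquad|\partial^\beta F|\le CF_R\,\rho(R)^{-\beta}\quad(F\in\cF).
\end{equation}
Consequently the sets $R^*$ have bounded overlap, and each is contained in $D$ or disjoint from it. Take bump functions equal to $1$ on $R$ and compactly supported in the interior of $R^*$, and divide by their sum. This gives a partition of unity $\{\psi_R\}$ on $\Omega$ with $|\partial^\beta\psi_R|\le C\rho(R)^{-\beta}$.

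\begin{lemma}\label{chains}
Let $L$ be a line parallel to $e_j$. The adapted boxes with $R^*\cap L\ne\emptyset$ can be divided into at most $C$ families, called chains, with the following properties. Different boxes in a chain have different values of $\rho_j$. If $R,R'$ are in one chain and $\rho_j(R)<\rho_j(R')$, then
\[
\rho_i(R)\le\rho_i(R')\quad(1\le i\le n),\qquad F_R\le CF_{R'}\quad(F\in\cF),
\]
and $|x-x'|\le C\rho_j(R')$ for $x\in L\cap R^*$ and $x'\in L\cap R'^*$.
\end{lemma}

\begin{proof}
By Lemma \ref{centres}, each set $L\cap R^*$ lies within distance $C\rho_j(R)$ of some point of $Z$. Group the boxes according to that point. If $R,R'$ are in one group and $\rho_j(R)\le\rho_j(R')$, then $|x-x'|\le C\rho_j(R')$. Lemma \ref{compare}, with base point $x'$, gives $\rho_i(R)\le C\rho_i(R')$ and $F_R\le CF_{R'}$.

If $\rho_j(R)=\rho_j(R')$, then all corresponding sides are comparable and $R$ lies in a fixed dilate of $R'$. So each value of $\rho_j$ occurs boundedly often in a group, and we may split the group to make these values distinct. Split once more according to the residues of all $\log_2\rho_i(R)$ modulo a large fixed integer. Then $\rho_i(R)\le C\rho_i(R')$ forces $\rho_i(R)\le\rho_i(R')$.
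\end{proof}

\section{Damped Oscillatory Integral Operators on $L^2$}

In this section and the next we fix $a\ne b$ and freeze all variables except $x=x_a$ and $y=x_b$. The estimates will be uniform in the frozen variables. We write
\[
H=\partial_a\partial_bS,\qquad h_R=h_{ab}(R),\qquad I_R=I_a,\qquad J_R=I_b.
\]
Fix $\kappa>0$, on which constants may now depend. Let $\cA$ be a finite family of adapted boxes with $\omega_{ab}(R)\ge\kappa$. For $R\in\cA$ let $\varphi_R$ be smooth and compactly supported in the interior of $R^*$, with
\begin{equation}\label{amp}
|\partial^\beta\varphi_R|\le\rho(R)^{-\beta},\qquad|\beta|\le k_0.
\end{equation}
Here $k_0=k_0(n,N)$ is sufficiently large. Define
\[
T_Rf(x)=\int e^{iS(x,y)}\varphi_R(x,y)f(y)\,dy,\qquad W_R=h_R^{1/2}T_R.
\]
We discard the boxes for which $R^*$ misses the $(x,y)$-plane under consideration.

\begin{theorem}\label{L2}
We have $\sum_{R\in\cA}h_R^{1/2}|\langle T_Rf,g\rangle|\le C\|f\|_2\|g\|_2$.
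\end{theorem}

Unimodular constants can be absorbed into the $\varphi_R$, so it is enough to bound $\sum W_R$ on $L^2$.

For $j\in\{a,b\}$ and $0\le k\le N$, give $R$ the label $+$ or $-$ if $\partial_j^kH$ has that strict sign throughout $R^*$, and the label $0$ otherwise. The list of these labels is the \emph{colour} of $R$. There are boundedly many colours. We therefore assume, here and in Section 4, that all boxes in $\cA$ have the same colour.

\begin{lemma}\label{colour}
Let $R,R'\in\cA$ and $j\in\{a,b\}$. Then $H$ has no zero on a segment parallel to $e_j$ that joins a point of $R^*$ to a point of $R'^*$.
\end{lemma}

\begin{proof}
Let $g$ be the restriction of $H$ to the segment. If $g^{(i)}$ has a zero, then $\sup|g^{(i)}|\le\ell\sup|g^{(i+1)}|$. If this happened for all $i\le N$, we would have
\[
\max_{i\le N}\sup|g^{(i)}|\le\ell\sup|g^{(N+1)}|\le\tfrac12\max_{i\le N}\sup|g^{(i)}|,
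\]
which is impossible because $g\not\equiv0$. So there is a least $k\le N$ for which $g^{(k)}$ has no zero.

Suppose that $k\ge1$. Then $g^{(k-1)}$ is strictly monotone and has a zero. Its modulus is largest at an endpoint $\xi$, say $\xi\in R^*$. Since all lower derivatives have zeros, $|g^{(k-1)}(\xi)|=m^H_{(k-1)e_j}(\xi)$. By \eqref{tenth}, this is at least $0.9\,m^H_{(k-1)e_j}(x_R)$, while $\partial_j^{k-1}H$ varies by at most $0.2\,m^H_{(k-1)e_j}(x_R)$ on $R^*$. The corresponding label of $R$ is thus nonzero, and $R'$ has the same label. Hence $g^{(k-1)}$ has the same strict sign at both endpoints. This is a contradiction, so $k=0$.
\end{proof}

For $R,R'\in\cA$ we abbreviate $I=I_R$, $I'=I_{R'}$, and so on, and put
\[
\delta=\min(|I|,|I'|),\qquad\bar h=\max(h_R,h_{R'}).
\]

\begin{lemma}\label{kernel}
The kernel $K$ of $T_R^*T_{R'}$ vanishes unless $I^*\cap I'^*\ne\emptyset$, $y\in J^*$ and $y'\in J'^*$. For $k<k_0$ it satisfies
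\[
|K(y,y')|\le C\delta\big(1+\bar h\delta|y-y'|\big)^{-k}.
\]
\end{lemma}

\begin{proof}
We have
\[
K(y,y')=\int e^{i\Phi(x)}\overline{\varphi_R(x,y)}\varphi_{R'}(x,y')\,dx,\qquad\Phi'(x)=\int_y^{y'}H(x,t)\,dt.
\]
The support assertion and the bound $C\delta$ are clear. Fix $x\in I^*\cap I'^*$ and $y\ne y'$. By Lemma \ref{centres}, the segment from $(x,y)$ to $(x,y')$ contains a point $\zeta\in\Omega$ with $r_b(\zeta)\ge c|y-y'|$. Apply Lemma \ref{compare} with base point $\zeta$, together with \eqref{symbol}. We obtain
\[
\bar h\le C|H(\zeta)|,\qquad\delta\le Cr_a(\zeta),
\]
and $|\partial_x^iH|\le C|H(\zeta)|r_a(\zeta)^{-i}$ on the whole segment.

Moreover, $|H|\ge0.9|H(\zeta)|$ on a part of the segment of length $c|y-y'|$. By Lemma \ref{colour}, $H$ does not change sign on the segment. Therefore
\[
|\Phi'(x)|\approx|H(\zeta)||y-y'|\ge c\bar h|y-y'|,\qquad|\Phi^{(i+1)}(x)|\le C\delta^{-i}|\Phi'(x)|.
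\]
The amplitude is supported in an interval of length $3\delta$, and its $i$-th derivative is $O(\delta^{-i})$. The lemma follows after $k$ integrations by parts.
\end{proof}

Taking $R=R'$ and using Schur's test, we get $\|W_R\|_{2\to2}\le C$. Put
\[
w_R=\frac1{h_R|I_R|}\le\frac{|J_R|}\kappa .
\]
The size of the kernel gives $\|W_R\|_{1\to2}\le Cw_R^{-1/2}$. We introduce the seminorm
\[
\|f\|_R=\inf\big\{w_R^{-1/2}\|f_0\|_1+\|f_1\|_2:\ f\chi_{J_R^*}=f_0+f_1\big\}.
\]
Then
\begin{equation}\label{single}
\|W_Rf\|_2\le C\|f\|_R,\qquad\int_{J_R^*}|f|\le C|J_R|^{1/2}\|f\|_R.
\end{equation}

\begin{lemma}\label{orth}
There are numbers $E(R,R')=E(R',R)\ge0$ such that
\[
|\langle W_Rf,W_{R'}f'\rangle|\le E(R,R')\|f\|_R\|f'\|_{R'},\qquad\sup_R\sum_{R'}E(R,R')^{1/2}\le C.
\]
\end{lemma}

\begin{proof}
If $I^*\cap I'^*=\emptyset$, take $E=0$. Otherwise let $\Delta$ be the diameter of $J^*\cup J'^*$, and put $X=\Delta/\min(|J|,|J'|)$. Apply Lemma \ref{compare}(ii) to points $(x,y)\in R^*$ and $(x,y')\in R'^*$. For all $i$ this gives
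\begin{equation}\label{temper}
\rho_i(R')\le C(\Delta/|J|)^{2nN}\rho_i(R),\qquad\rho_i(R)\le C(\Delta/|J'|)^{2nN}\rho_i(R').
\end{equation}
Suppose that $X\le t$. Then corresponding sides are comparable up to $Ct^{2nN}$. Moreover $J'$ is within distance $t|J'|$ of $J$, and the tripled sides in all other directions intersect. For fixed $R$ there are thus at most $Ct^{k_1}$ such boxes $R'$, where $k_1=k_1(n,N)$. It suffices to obtain $E=CX^{-2k_1-2}$.

If $|y-y'|\le c_0\max(r_b(x,y),r_b(x,y'))$ for some pair of points as above, then $|J|\approx|J'|$ by Lemma \ref{compare}(iii). In that case $X\le C$, and \eqref{single} suffices.

Otherwise $|y-y'|\ge c\max(|J|,|J'|)$ for all such pairs, and hence $|y-y'|\ge c\Delta$. Put $Y=\bar h\delta\Delta$. Lemma \ref{kernel} and \eqref{single} give, for $k+1<k_0$,
\[
|\langle W_Rf,W_{R'}f'\rangle|\le C\bar h\,\delta Y^{-k-1}(|J||J'|)^{1/2}\|f\|_R\|f'\|_{R'}\le CY^{-k}\|f\|_R\|f'\|_{R'}.
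\]
By symmetry we may assume that $\delta=|I|$. Then $\kappa\Delta/|J|\le h_R|I|\Delta\le Y$. Also, by \eqref{temper},
\[
\kappa\Delta/|J'|\le h_{R'}|I'|\Delta\le Y|I'|/|I|\le CY^{2nN+1}.
\]
Hence $X\le CY^{2nN+1}$, and we finish by taking $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
Since $\|f\|_R\le\|f\|_2$, Lemma \ref{orth} gives $\|W_R^*W_{R'}\|\le E(R,R')$. Exchanging $x$ and $y$ gives a bound of the same kind for $W_RW_{R'}^*$. The Cotlar--Stein lemma now applies.
\end{proof}

\section{Damped Oscillatory Integral Operators on $L^p$}

We keep the notation of Section 3. The next estimate takes the place of the Hardy space arguments in \cite{SY,X,Shi}.

\begin{theorem}\label{Lp}
For $1<p\le2$,
\[
\sum_{R\in\cA}h_R^{1/p'}|I_R|^{1-2/p}|\langle T_Rf,g\rangle|\le C_p\|f\|_p\|g\|_{p'}.
\]
\end{theorem}

\begin{lemma}\label{paley}
For $1<p<2$ we have $\sum_{R\in\cA}w_R^{1-p/2}\|f\|_R^p\le C_p\|f\|_p^p$.
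\end{lemma}

\begin{proof}
Let $v\ge0$ be integrable, and let $\cA'$ be the set of $R\in\cA$ with $\int_{J_R^*}v>w_R$. We claim that
\begin{equation}\label{weak}
\sum_{R\in\cA'}w_R\le C\int v.
\end{equation}
For $R\in\cA'$ choose one of the three dyadic thirds $\widetilde J_R$ of $J_R^*$ such that $v_R:=\int_{\widetilde J_R}v>w_R/3$. Then
\[
\sum_{R\in\cA'}w_R=\int v(y)\sum_{R\in\cA':\,y\in\widetilde J_R}\frac{w_R}{v_R}\,dy.
\]
For each box in the inner sum, $R^*$ meets the horizontal line at height $y$. Divide these boxes into chains by Lemma \ref{chains}. In one chain let $R_0$ be the box with the shortest $I_{R_0}$. For any $R$ in the chain, $h_{R_0}\le Ch_R$ and $|J_{R_0}|\le|J_R|$. The dyadic intervals $\widetilde J_{R_0}$ and $\widetilde J_R$ both contain $y$, so $\widetilde J_{R_0}\subset\widetilde J_R$. Hence
\[
\frac{w_R}{v_R}\le C\frac{|I_{R_0}|}{|I_R|}\,\frac{w_{R_0}}{v_{R_0}}\le3C\frac{|I_{R_0}|}{|I_R|}.
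\]
The lengths $|I_R|$ are distinct powers of two. The inner sum is therefore bounded, and \eqref{weak} follows.

Give $\cA$ the measure with mass $w_R$ at $R$, and consider the sublinear operator $Vf(R)=w_R^{-1/2}\|f\|_R$. For $q=1$ and $q=2$, the definition of $\|f\|_R$ gives
\[
Vf(R)^q\le w_R^{-1}\int_{J_R^*}|f|^q.
\]
By \eqref{weak} with $v=|f|^q/t^q$, the operator $V$ is of weak type $(q,q)$. The Marcinkiewicz theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
The case $p=2$ is Theorem \ref{L2}. Let $p<2$. Again it suffices to bound the operator $\sum h_R^{1/p'}|I_R|^{1-2/p}T_R$ on $L^p$.

Fix $f$. Discard the boxes with $\|f\|_R=0$, for which $T_Rf=0$, and put
\[
u_R=|I_R|^{1/2}\,W_Rf/\|f\|_R.
\]
This function is supported in $I_R^*$, so $\|u_R\|_1\le C|I_R|$ by \eqref{single}. By Lemma \ref{orth} and Schur's test,
\[
\Big\|\sum c_Ru_R\Big\|_2^2\le C\sum|c_R|^2|I_R|
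\]
for all scalars $c_R$. The Riesz--Thorin theorem, applied to the map $(c_R)\mapsto\sum c_Ru_R$, gives
\[
\Big\|\sum c_Ru_R\Big\|_p^p\le C\sum|c_R|^p|I_R|.
\]
Choose $c_R=h_R^{1/p'-1/2}|I_R|^{1/2-2/p}\|f\|_R$. Then
\[
c_Ru_R=h_R^{1/p'}|I_R|^{1-2/p}T_Rf,\qquad c_R^p|I_R|=w_R^{1-p/2}\|f\|_R^p.
\]
The theorem follows from Lemma \ref{paley}.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{general}]
{\bf Step 1. The lower bound.}
Let $R\subset D$ be flat, and let $R_0$ be the concentric box whose sides are $n$ times shorter. Let $x^0$ be its centre. Move from $x^0$ to $x\in R_0$ one coordinate at a time. In each increment of $S$, replace the coordinates already moved by those of $x^0$. This gives real functions $\phi_j$ such that, on $R_0$,
\[
\Big|S(x)-\sum_j\phi_j(x_j)\Big|\le\sum_{a<b}\frac{|I_a||I_b|}{n^2}\sup_R|\partial_a\partial_bS|\le\frac12.
\]
Test with $f_j$ equal to $e^{-i\phi_j}$ on the $j$-th side of $R_0$ and to zero elsewhere. We obtain $\|e^{iS}|P|^\sigma\chi_D\|_\theta\ge B/(2n)$.

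\medskip
{\bf Step 2. Admissible weights.}
We turn to the upper bound on $U$. By \eqref{onbox}, the functions
\[
\varphi_R=c(1+|z|)^{-k_0}\psi_R\,(|P|/P_R)^z
\]
satisfy \eqref{amp}. Put $\Lambda_R(f)=\int e^{iS}\varphi_R\prod f_j(x_j)\,dx$. Since $\chi_D$ is constant on each $R^*$, it suffices to prove
\begin{equation}\label{goal}
\sum_{R\subset D}P_R^\sigma|\Lambda_R(f)|\le CB\prod_j\|f_j\|_{p_j},
\end{equation}
where $R$ runs over any finite set of adapted boxes in $D$.

Call a positive function $v$ on a finite family $\cA$ \emph{admissible for} $\eta\in[0,1]^n$ if
\[
\sum_{R\in\cA}v_R|\Lambda_R(f)|\le C\prod_j\|f_j\|_{1/(1-\eta_j)}.
\]
A weighted geometric mean of admissible weights is admissible for the corresponding convex combination of the vectors $\eta$. For two weights $v,v'$, this is multilinear complex interpolation applied to $\sum\epsilon_Rv_R^{1-\zeta}(v'_R)^{\zeta}\Lambda_R$ with arbitrary $|\epsilon_R|=1$. The general case follows by iteration. We have three kinds of admissible weights.
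\begin{itemize}
\item[(W0)] The weight $1$ is admissible for $\eta=0$, by bounded overlap.
\item[(W1)] If each line parallel to $e_j$ meets at most $C$ of the sets $R^*$, $R\in\cA$, then $\rho_j^{-1}$ is admissible for $\eta=e_j$. To see this, take absolute values and integrate in $x_j$ first.
\item[(W2)] If $\omega_{ab}\ge\kappa$ on $\cA$ and $0<s\le1/2$, then $h_{ab}^s\rho_a^{2s-1}$ is admissible for $\eta=(1-s)e_a+se_b$. This is Theorem \ref{Lp} with $s=1/p'$, integrated over the frozen variables.
\end{itemize}

{\bf Step 3. A choice of exponents for each box.}
Consider arrays $\nu_{ab}=\nu_{ba}\ge0$ ($a\ne b$), with $\nu_{ab}=0$ whenever $\partial_a\partial_bS\equiv0$, such that
\[
t_a:=\theta_a-\sum_b\nu_{ab}\ge0\qquad(1\le a\le n).
\]
They form a compact polytope. For an adapted box $R\subset D$ put
\[
V_R(\nu)=P_R^\sigma\rho^\theta\prod_{a<b}\omega_{ab}^{-\nu_{ab}}=P_R^\sigma\prod_a\rho_a^{t_a}\prod_{a<b}h_{ab}^{-\nu_{ab}},
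\]
omitting factors with $\nu_{ab}=0$. Choose a vertex $\nu$ that minimizes $V_R$. Then $\omega_{ab}\ge1$ whenever $\nu_{ab}>0$, since otherwise we could decrease $V_R$ by setting $\nu_{ab}=0$.

By linear programming duality there are $\tau_a\ge0$ with $e^{\tau_a+\tau_b}\ge\omega_{ab}$ for all $a\neq b$ and
\[
\sum_a\theta_a\tau_a=\sum_{a<b}\nu_{ab}\log\omega_{ab}.
\]
By \eqref{onbox}, a box inside $R$ with sides $\frac12e^{-\tau_a}\rho_a$ is flat. Hence $V_R(\nu)\le CB$.

Call $j$ \emph{isolated} if $\theta_j>0$ and $\nu_{jb}=0$ for all $b$. Let $\epsilon\in(0,1)$ be a small constant, to be fixed in Step 4. Suppose that $j$ is isolated and that $\omega_{aj}\ge\epsilon\omega_{ab}$ for some pair with $\nu_{ab}>0$. We then transfer the amount $\min(\nu_{ab}/2,\theta_j)$ from $\nu_{ab}$ to $\nu_{aj}$. The new array is still in the polytope, it has one isolated index fewer, and $V_R$ is multiplied by at most $\epsilon^{-1}$. After at most $n$ transfers we reach an array $\nu=\nu(R)$ with these properties:
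\begin{itemize}
\item[(a)] $V_R(\nu)\le C_1B$, for a constant $C_1$;
\item[(b)] $\omega_{ab}(R)\ge\kappa:=\epsilon^n$ whenever $\nu_{ab}>0$;
\item[(c)] $\omega_{aj}(R)<\epsilon\omega_{ab}(R)$ whenever $j$ is isolated and $\nu_{ab}>0$.
\end{itemize}
The possible arrays $\nu(R)$ lie in a finite set determined by $\theta$. We may therefore fix $\nu$ and consider only the boxes with $\nu(R)=\nu$. For $k\ge0$, let $\cA_k$ be the family of those with
\[
2^{-k-1}C_1B<V_R\le2^{-k}C_1B,\qquad V_R:=V_R(\nu).
\]

{\bf Step 4. Lines in an isolated direction.}
We claim that if $j$ is isolated, then each line $L$ parallel to $e_j$ meets at most $C$ of the sets $R^*$, $R\in\cA_k$.

Let $R,R'\in\cA_k$ belong to one chain of $L$, with $\rho_j(R)<\rho_j(R')$. Join $x'\in L\cap R'^*$ to $x\in L\cap R^*$ by a segment, whose length is at most $C\rho_j(R')$. Suppose that $\nu_{ab}>0$. By Lemma \ref{compare}(i), \eqref{symbol} and (c), on this segment we have
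\[
|\partial_j(\partial_a\partial_bS)|=|\partial_b(\partial_a\partial_jS)|\le C\frac{h_{aj}(R')}{\rho_b(R')}\le C\epsilon\frac{h_{ab}(R')}{\rho_j(R')}.
\]
This is trivially true if $\partial_a\partial_jS\equiv0$. The constant does not depend on $\epsilon$. Fixing $\epsilon$ small enough, we conclude from \eqref{onbox} that $h_{ab}(R)\ge h_{ab}(R')/2$.

Lemma \ref{chains} gives $P_R\le CP_{R'}$ and $\rho_i(R)\le\rho_i(R')$ for all $i$. Since $\sigma\ge0$, all $t_i\ge0$ and $t_j=\theta_j$, it follows that
\[
V_R\le C\Big(\frac{\rho_j(R)}{\rho_j(R')}\Big)^{\theta_j}V_{R'}.
\]
But $V_R\approx V_{R'}$ and $\theta_j>0$, so $\rho_j(R)\approx\rho_j(R')$. Each chain thus contains boundedly many members of $\cA_k$, which proves the claim.

\medskip
{\bf Step 5. Summation.}
For each $a$ that has some $\nu_{ab}>0$, divide $t_a$ into equal parts $t_{ab}$, one for each such $b$. On $\cA_k$ we take the geometric mean of the following weights.
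\begin{itemize}
\item For each ordered pair $(a,b)$ with $\nu_{ab}>0$, take (W2) with $s=\nu_{ab}/(2(\nu_{ab}+t_{ab}))$ and with exponent $\nu_{ab}+t_{ab}$. This is allowed by (b). It contributes the factor $h_{ab}^{\nu_{ab}/2}\rho_a^{-t_{ab}}$ and the vector $(\nu_{ab}/2+t_{ab})e_a+(\nu_{ab}/2)e_b$.
\item For each isolated $j$, take (W1) with exponent $\theta_j=t_j$. This is allowed by Step 4.
\item Take (W0) with exponent $1-|\theta|$.
\end{itemize}
The exponents add up to $1$ and the vectors add up to $\theta$. Hence the weight
\[
\prod_a\rho_a^{-t_a}\prod_{a<b}h_{ab}^{\nu_{ab}}=P_R^\sigma/V_R
\]
is admissible for $\theta$ on $\cA_k$, uniformly in $k$. Therefore
\[
\sum_{R\in\cA_k}P_R^\sigma|\Lambda_R(f)|\le C2^{-k}B\prod_j\|f_j\|_{p_j}.
\]
Summing over $k$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Map $[-A,A]^n$ onto $Q$ by a translation and a dilation. This preserves degrees, complexity and flatness, and multiplies both sides of each inequality in \eqref{two} by the same factor. Apply Theorem \ref{general} with $N=d$ and $M_\gamma=1$, and let $A\to\infty$.
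\end{proof}

\begin{proof}[Proof of Theorem \ref{vdc}]
For every real smooth $F$ on a box $R$,
\begin{equation}\label{diff}
\inf_R|\partial^\beta F|\prod_j|I_j|^{\beta_j}\le C_\beta\sup_R|F|.
\end{equation}
Indeed, the iterated difference of $F$ of order $\beta$, with steps $|I_j|/\beta_j$ for $\beta_j>0$, equals $\prod(|I_j|/\beta_j)^{\beta_j}$ times an average of $\partial^\beta F$. It is also at most $2^{|\beta|}\sup_R|F|$ in modulus.

Let $\alpha$ be mixed, with $\alpha_a,\alpha_b\ge1$, and let $R$ be flat for $\lambda S$. Apply \eqref{diff} with $F=\partial_a\partial_bS$ and $\beta=\alpha-e_a-e_b$. We get
\[
\inf_R|\partial^\alpha S|\prod_j|I_j|^{\alpha_j}\le C|\lambda|^{-1}.
\]
Now (i) follows from Theorem \ref{main} with $P=1$. Part (ii) follows with $P=\partial^\alpha S$ and $\sigma=1/|\alpha|$; it is trivial if $\partial^\alpha S\equiv0$. For (iii), use the zero phase and the domain $D\cap\{|S|\le\varepsilon\}$. By \eqref{diff}, every box in this domain has $\prod|I_j|^{\alpha_j}\le C\varepsilon/\mu$.

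For the last assertion, note that $|I_j|\le1$. A common bound for $\prod|I_j|^{\beta_j}$, $\beta\in\mathcal V$, is then also a bound for $\prod|I_j|^{\alpha_j}$ when $\alpha$ is in the stated convex hull.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Use Theorem \ref{vdc}(i) with $D=\{|\partial_x^k\partial_y^lS|\ge\mu\}$. We have $\varphi=\varphi\chi_D$. Expand $\varphi$ by Fourier inversion, and note that a factor $e^{i(\xi x+\eta y)}$ does not change the norm.
\end{proof}

\section{Analytic and smooth phases}

\begin{lemma}\label{noether}
Let $\mathcal T$ be compact and let $F$ be real analytic near $Q\times\mathcal T$. Then all the functions $F(\cdot,t)$, $t\in\mathcal T$, belong to one class $\cP(N,M)$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the ring of germs of real analytic functions at a point of $Q\times\mathcal T$. It is Noetherian, and hence so is $\mathcal O[X_1,\dots,X_n]$. Thus the ideal generated by all $(\partial_x^\gamma F)X^\gamma$ is generated by those with $\gamma\le\bN$, for some $N$. Comparing coefficients of $X^\gamma$, we find germs $g_{\gamma\beta}$ with
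\[
\partial_x^\gamma F=\sum_{\beta\le\gamma\wedge\bN}g_{\gamma\beta}\,\partial_x^\beta F.
\]
The finitely many identities with $\gamma\le(N+1,\dots,N+1)$ hold on a common neighbourhood. By differentiating and substituting these identities, we obtain inductively such an identity for every $\gamma$ on the same neighbourhood. Hence $m_\gamma\le M_\gamma m_{\gamma\wedge\bN}$ on a smaller, compact neighbourhood. Cover $Q\times\mathcal T$ by finitely many of these, and take the largest $N$ and $M_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
By Lemma \ref{noether}, Theorem \ref{general} applies uniformly in $t$. It is also uniform in $\lambda$, since $\cP(N,M)$ is closed under multiplication by constants. The proof of Theorem \ref{vdc} is unchanged. In part (iii) we regard $\varepsilon$ as one more parameter, as we may assume $\varepsilon\le\sup|S|$.
\end{proof}

Some smooth phases are covered too. Suppose that $F\in C^\infty(Q)$ and that $\max_{k\le N}|\partial_j^kF|\ge c>0$ on $Q$ for each $j$. Then $m_{\gamma\wedge\bN}\ge c$ unless $\gamma\le\bN$, so $F\in\cP(N,M)$ for some $M$. In particular, Theorem \ref{general} applies to a smooth phase on the unit square if $S''_{xy}$ vanishes to finite order in $x$ and to finite order in $y$ at each point. If also $|\partial_x^k\partial_y^lS|\ge\mu$ on the square, we obtain \eqref{model} for cut-offs supported there. See Comech \cite{C} for earlier estimates under finite type hypotheses.

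We close with two limitations of our results.

\medskip
\noindent{\bf The range $|\theta|\le1$.} Take $S=0$, $P=1$ and
\[
D=\{x\in Q:\ |x_1+\dots+x_n-n/2|\le\varepsilon\}.
\]
Every box in $D$ has sides at most $2\varepsilon$, so $B\le(2\varepsilon)^{|\theta|}$. Testing with $f_j=\chi_{[0,1]}$ gives $\|\chi_D\|_\theta\ge c\varepsilon$. Thus Theorem \ref{main} fails whenever $|\theta|>1$. We do not determine the norm in that range; decay estimates for large $p_j$ can be found in \cite{GGX}.

\medskip
\noindent{\bf General smooth phases.} Xiao \cite{X} asks whether \eqref{model} holds uniformly for smooth phases, possibly with a constant that depends on higher derivatives. We have not settled this. Already for $(k,l)=(1,2)$, a positive answer would imply a maximal estimate for the Fourier extension operator of the parabola.

Indeed, suppose that \eqref{model} holds on the unit square with one constant for all phases in a $C^\infty$ neighbourhood of $xy^2$. Given $A>0$ and a smooth real function $\xi$, put
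\[
S_\delta(x,y)=xy^2+\delta A^{-1}\xi(Ax)\,y,\qquad\lambda=A\delta^{-2}.
\]
Then $S_\delta\to xy^2$ in $C^\infty$ as $\delta\to0$, and $\lambda S_\delta(x,\delta y)=Axy^2+\xi(Ax)y$. Applying \eqref{model} to $f(\cdot/\delta)$, with $f$ supported in $[0,1]$, gives
\[
\int_0^A\Big|\int_0^1e^{i(ty^2+\xi(t)y)}f(y)\,dy\Big|^3dt\le C\|f\|_3^3,
\]
with $C$ independent of $A$ and $\xi$. Approximating measurable functions $\xi$ by smooth ones, we would obtain
\[
\int_0^\infty\sup_{\xi\in\bR}\Big|\int_0^1e^{i(ty^2+\xi y)}f(y)\,dy\Big|^3dt\le C\|f\|_3^3.
\]
We do not know whether this inequality is true.

\end{document}
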